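\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\cO{\mathcal{O}}
\def\hO{\widehat{\mathcal{O}}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\W{\mathcal{W}}
\def\sH{\mathsf{H}}
\def\ba{\mathbf{a}}
\def\bw{\mathbf{w}}
\def\ho{\widehat{\otimes}}
\def\wt{\widetilde}
\def\ov{\overline}
\def\ra{\rightarrow}
\def\Tr{\mathrm{Tr}}
\def\av{\mathrm{av}}

\begin{document}
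\title{Classicality in singular weight over some unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the classicality theorem for Shen's eigenvarieties, attached to unitary Shimura varieties with signature $(1,n-1)\times(0,n)\times\cdots\times(0,n)$, to the weights of holomorphic limits of discrete series. For irreducible Galois representations, the slope condition on $U_1$ is replaced there by the Hodge-Tate property, which is necessary and sufficient. No $p$-distinguishedness or multiplicity one hypothesis is needed, and the sufficiency holds also at infinite $U_1$-slope. We also prove classicality at arbitrary finite slopes, for de Rham representations with a simple first crystalline period.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The classicality theorems of Hida and Coleman compare the slope of an eigenform with its weight, and they say nothing about modular forms of weight one. In that weight the right criterion was found by Pan \cite{P}: an overconvergent eigenform is classical when its Galois representation is Hodge-Tate. His proof uses the Kirillov model given by $q$-expansions. Boxer, Calegari, Gee and Pilloni \cite{BCGP} proved an analogue for ordinary Siegel forms of genus two and weight two, under a multiplicity one hypothesis which they verify by patching at $p$-distinguished points.

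In this paper we consider the eigenvariety $w:\cE\ra\W$ constructed by Shen \cite{Sh} for the Shimura varieties of Harris-Taylor, at a place $\varpi$ of the CM field $F$ with $F_\varpi=\Q_p$. By Theorem 1.1 of loc. cit., each point $x$ has a Galois representation $\rho_x$, and a point of weight $\kappa=(k_1,\dots,k_n)\in\Z^{n-1}_+\times\Z$ is classical if
\begin{equation}\label{slope}
v(\Theta_x(U_i))<k_{n-i}-k_{n-i+1}+1\quad (2\leq i\leq n-1)
\end{equation}
and $v(\Theta_x(U_1))<k_n+k_{n-1}-n+1$. The last inequality never holds on the wall
\begin{equation}\label{wall}
k_n+k_{n-1}=n-1,
\end{equation}
which carries the holomorphic limits of discrete series. We prove a classicality theorem on this wall.

The related results that we know for these varieties concern regular weights. Slope criteria were obtained by Johansson \cite{Jo}, and in great generality by Boxer and Pilloni \cite{BP}, who point out that no numerical criterion can be expected in singular weight. Criteria in terms of the de Rham property are due to Qiu and Su \cite{QS} for unitary Shimura curves and to Matsumoto \cite{M} for some unitary Shimura surfaces. See also the work of Jiang \cite{J1,J2} on Hilbert modular varieties.

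We keep the assumptions of \cite{Sh} on the Shimura datum. The space $M_\kappa^\dag$ of overconvergent forms of arbitrary level at $p$ is defined in subsection 2.2. The function $\alpha$ on $\cE$ is the eigenvalue of $U_1$ up to a central Hecke operator, see subsection 2.3. Irreducible always means absolutely irreducible. Our main theorem is as follows.

\begin{theorem}\label{main}
Let $\kappa\in\Z^{n-1}_+\times\Z$ satisfy $k_n+k_{n-1}=n-1$.
\begin{enumerate}
\item Let $x\in w^{-1}(\kappa)$ satisfy \eqref{slope}, with $\rho_x$ irreducible. Then $\Theta_x$ comes from a classical eigenform of weight $\kappa$ on $X$ if and only if $\rho_x$ is Hodge-Tate at $\varpi$.
\item Let $f\in M^\dag_\kappa$ be an eigenform for the prime to $p$ Hecke algebra, with $\rho_f$ irreducible and Hodge-Tate at $\varpi$. If $n\geq3$, assume that $U_2f=uf$ with $v(u)<k_{n-2}-k_{n-1}+1$. Then $f$ is classical.
\item Let $f\in H^0(X(v),\omega^\kappa)$ be an eigenform with arbitrary finite slopes, and $x\in\cE$ the associated point. Assume that $\rho_x$ is irreducible and de Rham at $\varpi$, and that $D_{crys}(\rho_x^\vee(-k_n))^{\varphi=\alpha(x)}$ has dimension one. Then $f$ is classical.
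\end{enumerate}
\end{theorem}

In (2) and (3) it is the form itself, and not only its eigensystem, which is classical. In (2) nothing is assumed about $U_1,U_3,\dots,U_{n-1}$, so $f$ may have infinite slope. In (1) and (2) the Frobenius eigenvalues at $\varpi$ may coincide. No part has a hypothesis on the residual representation or on multiplicities. For $n=2$, part (2) is the analogue of Pan's theorem for these Shimura curves. For $n\geq3$ one would like a statement with no condition at $\varpi$ except the de Rham property. We do not reach it, see Remark \ref{open}.

Here is the idea of (2). Following Howe \cite{Ho1} and Pan, one attaches to $f$ some classes in completed cohomology, and we show that on the wall they vanish only if $f$ is classical. We then apply to $f$ the logarithm of a theta operator. For a modular form $\sum a_mq^m$ this would give $\sum_{p\nmid m}a_m\log(m)q^m$. The result is nearly overconvergent and has the same Hecke eigenvalues as $f$, and on the wall its non-holomorphic part vanishes. If $f$ is not classical, it produces a Jordan block for the Sen operator of $\rho_f$.

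In section 2 we fix the notation. In section 3 we construct the cohomology classes and relate them to analytic continuation. Section 4 contains two facts on completed cohomology. In section 5 we prove part (2). In section 6 we use families to prove parts (1) and (3).

\section{Shimura varieties and overconvergent forms}
\subsection{The period map}
We use the notation of \cite{Sh} section 2. In particular $X$ and $Y$ have Iwahori and maximal level at $\varpi$, and $H$ is the universal $p$-divisible group of dimension one and height $n$. The tame level $K^p$ is fixed and $\TT=\TT^{K^p}$. We write $X_K$ for the variety of level $K=K^pK_p$, where $K_p=K_\varpi K_p^\varpi$ and $K_\varpi\subset GL_n(\Q_p)$. Put $d=n-1$ and $C=\mathbb{C}_p$.

The finite extension $L$ of $F_\varpi=\Q_p$ is both base field and coefficient field, and we enlarge it freely. Thus $G_L$ is open in the decomposition group of $G_F$ at $\varpi$. The cyclotomic character $\chi$ has Sen weight $1$. We use Tate's theorem in the following form.
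\begin{itemize}
\item[(T)] Let $E$ be a Banach space with trivial action and $i\in\Z$. If $m,m_0\in E\ho C(i)$ satisfy $\sigma m=m+\log\chi(\sigma)\,m_0$ for all $\sigma\in G_L$, then $m_0=0$.
\end{itemize}

Let $\PP$ be the space of lines in $\Q_p^n$, with coordinates $x_1,\dots,x_n$ and quotient bundle $Q=\cO^n/\cO(-1)$. Put $z_j=x_j/x_1$ and $o=[1:0:\cdots:0]$. Let $D_i=\{|x_j|\leq|x_i|,\ \forall j\}$ and $D_I=\bigcap_{i\in I}D_i$. A \emph{standard affinoid} is a $GL_n(\Q_p)$-translate of some $D_I$.

Let $X_\infty$ be the perfectoid Shimura variety over $C$ of infinite level at $p$, and $\pi:X_\infty\ra\PP$ the Hodge-Tate period map (\cite{S2} Theorem IV.1.1, \cite{CS}, \cite{JL}). It is equivariant for $GL_n(\Q_p)$ and $G_L$, and invariant under the prime to $p$ correspondences. We have $\pi^*\cO(-1)=\mathrm{Lie}H(1)$ and $\pi^*Q=\omega_{H^D}$. For a standard affinoid $U$, the space $\pi^{-1}(U)$ is affinoid perfectoid. It is the preimage of an affinoid $X_K(U)\subset X_K$ for $K_p$ small, and the functions of finite level are dense in its functions. We fix a generator of $\Z_p(1)$, so that the $x_i$ become sections of $\omega_H$ on $X_\infty$.

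\begin{lemma}\label{hasse}
For $K_p$ small there is a finite flat map $e:X_K\ra\PP$ with $e^{-1}(D_I)=X_K(D_I)$ for all $I$. For any $r_0$, the functions $g/(x_1\cdots x_n)^r$, with $r\geq r_0$ and $g$ a classical section of $\omega_H^{nr}$ of some level, span a dense subspace of $\hO(\pi^{-1}D_{1\dots n})$.
\end{lemma}
\begin{proof}
As in the proof of \cite{S2} Theorem IV.3.1, $X_K$ has a formal model on which $\omega_H$ is ample and the $x_i$ are defined modulo $p$. Lifting a power gives classical forms $e_i\equiv x_i^m \pmod p$. They have no common zero, so they define a finite map $e$, which is flat as both sides are smooth. Now $X_K(D_{1\dots n})$ is a Weierstrass domain in the affine variety $e_1\cdots e_n\neq0$. So the functions $g/(e_1\cdots e_n)^r$ are dense there. We may take $r$ large and divisible by a large power of $p$, and then $(e_i/x_i^m)^r$ is close to $1$.
\end{proof}

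\subsection{Automorphic vector bundles and Hecke operators}
Attach to $\kappa$ the integers
\[h_1=-k_n,\qquad h_j=k_{n+1-j}+j-n-1\quad(2\leq j\leq n).\]
Then $h_2<\dots<h_n$, and \eqref{wall} says that $h_1=h_2$. In that case we write $h$ for the common value.

The factor $\omega^\tau$ of $\omega^\kappa$ given by the fixed weights away from $\tau$ is trivialized on $X_\infty$ by an algebraic representation $V^\tau$ of $K_p^\varpi$, since the groups $A[\varpi_i^\infty]$ are \'etale for $i\geq2$. With $S$ denoting a Schur functor, put
\[\cV=S_{(k_1,\dots,k_{n-1})}Q\otimes\cO(k_n)\otimes V^\tau,\qquad \cA=\cV\otimes\Omega_{\PP}^d.\]
Then $\cF(U):=H^0(X_K(U),\omega^\kappa)$ is the space of sections of $\pi^*\cV$ on $\pi^{-1}(U)$ which are fixed by $K_p$ and on which $G_L$ acts by $\chi^{h_1}$.

Let $M=GL_1\times GL_{n-1}$, and let $M^\circ$ be the affinoid subgroup of elements $\equiv1\pmod{p^2}$. Over $D_i$, the standard bases of $\cO(-1)$ and $Q$ give a basis $\bw$ of $\mathrm{Lie}H\oplus\omega_{H^D}$ on $\pi^{-1}(D_i)$, and
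\begin{equation}\label{frame}
\sigma\bw=\bw\cdot\mathrm{diag}(\chi(\sigma)^{-1},1,\dots,1)\qquad(\sigma\in G_L).
\end{equation}
By density there is a basis $\bw'\in\bw M^\circ$ defined on $X_K(D_i)$ for $K_p$ small. Let $I$ be an analytic Banach representation of $M^\circ$. It defines a $K_p$-equivariant bundle on $D_i$. In the basis $\bw'$, the pull-back of this bundle is $\hO\ho I$, where $K_p$ acts trivially on $I$ and $G_L$ acts on $I$ through $\chi:G_L\ra GL_1$.

For example, let $s$ be the coordinate on a small disc about $0$, and let $U$ be a standard affinoid on which $x_i$ does not vanish. We can form $\cV_s=\cV\cdot x_i^s$ and $\cA_s=\cA\cdot x_i^s$ on $U$. For sufficiently divisible integers $s$, they specialize to the bundles for the weight $(k_1,\dots,k_{n-1},k_n+s)$. Let $\cF_s(U)$ be the space of $K_p$-invariant sections of $\pi^*\cV_s$ on which $G_L$ acts by $\chi^{h_1-s}$. For $K_p$ small it is the completed tensor product of $\cF(U)$ with the functions on the disc. In general it is a direct summand of such a module. Unless we say otherwise, $i=1$.

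Define $M_\kappa^\dag=\varinjlim \cF(U)$, the limit being over all $K_p$ and all neighborhoods $U$ of $o$. Classical forms of any level at $p$ inject into it by Lemma \ref{hasse}, and its elements of this kind are called classical. The fiber $\pi^{-1}(o)$ covers the multiplicative ordinary locus, and $H^0(X(v),\omega^\kappa)\subset M_\kappa^\dag$ for small $v$.

The upper triangular Borel subgroup $B(\Q_p)$ fixes $o$, and acts smoothly on $M_\kappa^\dag$ by pull-back. Let $N_i\subset B$ be the unipotent radical of the parabolic subgroup of type $(i,n-i)$, and $t_i=\mathrm{diag}(1_i,p1_{n-i})$. We rescale $t_i^*$ by a power of $p$ so that the least valuation of its eigenvalues on the fiber $\cV_o$ is $0$. On the forms fixed by $N_i(\Z_p)$ we put
\[U_i=p^{i-n}\sum_{\gamma\in N_i(\Z_p)/t_i^{-1}N_i(\Z_p)t_i}\gamma^*t_i^*.\]
These are the operators of \cite{Sh}, up to a central operator of slope zero. (We read the factor $p^{-in}$ in subsection 4.2 of loc. cit. as $p^{i-n}$, in agreement with the case $i=1$ there.) In Theorem \ref{main} (2) it is understood that $f$ is fixed by $N_2(\Z_p)$. For $n=2$ we let $N_2$, $t_2$ and $U_2$ be trivial.

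\subsection{Galois representations}
Call a place of $F$ \emph{good} if it has degree one over a prime $l\neq p$ at which $K$ is hyperspecial. We normalize the representation $\rho_y$ of an eigensystem $y$ by asking that the characteristic polynomials of Frobenius at good places be the Hecke polynomials. Other conventions differ by a dual and a twist which is de Rham at $\varpi$. An overconvergent eigenform $f$ has such a representation $\rho_f$, since by the proof of Lemma \ref{hasse} it is congruent to classical forms modulo any power of $p$.

Let $h_1<\dots<h_n$, and let $R_y\neq0$ be an eigenspace of the semisimple $\TT$-module $H^d(X_{K,\ov F},H^0(\PP,\cA))$. We use the following facts.
\begin{itemize}
\item[(G1)] $R_y$ and $\rho_y$ are de Rham at $\varpi$, with Sen weights among, respectively equal to, $h_1,\dots,h_n$. If $\rho_y$ is irreducible, all the constituents of $R_y$ are isomorphic to it (\cite{HT} III.2, VII.1).
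\item[(G2)] Every $g\in G_F$ acting on $R_y$ is killed by the characteristic polynomial of $\rho_y(g)$. This is the congruence relation (\cite{W}, \cite{Wu}) combined with Chebotarev's theorem.
\item[(G3)] For a classical eigensystem of Iwahori level whose weight is very regular with respect to its slopes, $\rho_y^\vee(h_1)$ is crystalline at $\varpi$. Its Frobenius eigenvalue of least valuation is the eigenvalue of an operator $\alpha$, the product of $U_1$ and a central Hecke operator (\cite{HT} Theorem VII.1.9, cf. \cite{BC} 7.5).
\end{itemize}
The center acts through the closure of $\TT$, so $\alpha$ is an invertible function on $\cE$.

\section{Cohomology classes and analytic continuation}
\subsection{Two maps}
For a Banach representation $\cB$ of $K_p$, put $\sH(\cB)=H^d(X_{K,C},\cB\ho\hO)$, computed on the pro-\'etale site. Let $U$ be a $K_p$-stable standard affinoid. The graph $\Gamma\simeq\pi^{-1}(U)$ of $\pi$ is cut out in $X_\infty\times U$ locally by a regular sequence, with normal bundle $\pi^*T_{\PP}$. The Koszul complex and the restriction give maps
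\begin{equation}\label{gysin}
\Gamma_*\pi^*\cV[-d]\longrightarrow pr_2^*\cA\longrightarrow\Gamma_*\pi^*\cA.
\end{equation}
The $K_p$-equivariant cohomology of the middle term is $R\Gamma(X_{K,C},\cA(U)\ho\hO)$. For the last term, recall that on an affinoid
\begin{equation}\label{scholze}
H^q(X_K(U)_C,\hO)=\Omega^q(X_K(U))\ho C(-q)
\end{equation}
by \cite{S1}. Moreover $\pi^*\Omega^1_\PP=T_{X_K}\otimes\hO(1)$ by the Kodaira-Spencer isomorphism. So the last term has top cohomology $\cF(U)\ho C$, in degree $d$. We obtain
\[a:\cF(U)\ra\sH(\cA(U)),\qquad b:\sH(\cA(U))\ra\cF(U)\ho C.\]
These maps commute with $G_L$, with restriction in $U$, with change of level and with translation by $GL_n(\Q_p)$. Hence they commute with the Hecke operators. They are defined in the same way for $\cA_s$, and for $U=\PP$ with $\cA(U)$ replaced by $R\Gamma(\PP,\cA)$. For modular curves, $a$ is due to Howe \cite{Ho1} and Pan \cite{P}, and $b$ is the Eichler-Shimura map of \cite{AIS}.

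\begin{proposition}\label{ba}
On $\cF_s(U)$ we have $ba=P(s)$, where $P(s)$ is a non-zero constant multiple of $\prod_{j\geq2}(h_j-h_1+s)$.
\end{proposition}
\begin{proof}
It suffices to treat infinitely many integers $s$. So we may take $s=0$ and $h_1<h_2$. Then $R\Gamma(\PP,\cA)$ is an algebraic representation $V$ in degree $0$. We may ignore the constant factor $V^\tau$.

The map $ba$ is the cup product with the pull-back of the class of $\cV[-d]\ra V\otimes\cO\ra\cA$ in $H^d(\PP,\mathcal{E}nd(\cV)\otimes\Omega^d)^{GL_n}$. This space is dual to $\mathrm{End}_{GL_n}(\cV)=L$, so it is spanned by $1\otimes c_1^d$, where $c_1$ is the hyperplane class. By Serre duality the trace of our class is $\pm\dim V$. By Weyl's formula the class is therefore
\[\pm\frac{\dim V}{\mathrm{rk}\,\cV}\,c_1^d=\pm\frac1{d!}\prod_{j\geq2}(h_j-h_1)\,c_1^d.\]
Now $c_1$ is the class of $0\ra\cO(-1)\ra\cO^n\ra Q\ra0$. Its pull-back is the class of the Hodge-Tate sequence, which under \eqref{scholze} is the Kodaira-Spencer isomorphism (see \cite{RC}). Hence $\pi^*c_1^d$ is a non-zero constant.
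\end{proof}

\subsection{Analytic continuation}
From now on $\kappa$ satisfies \eqref{wall}. Thus $P$ has a simple zero at $s=0$, and $R\Gamma(\PP,\cA)=0$ by Bott's theorem.

Let $q:\mathrm{Fl}\ra\PP$ be the variety of flags $V_1\subset V_2\subset\cO^n$. Then $\cA=q_*\cL$ with
\[\cL=V_1^{d-k_n}\otimes(V_2/V_1)^{k_{n-1}-1}\otimes S_{(k_1-1,\dots,k_{n-2}-1)}(\cO^n/V_2)\otimes V^\tau.\]
By \eqref{wall}, $\cL$ is the tensor product of $V_1=\cO(-1)$ with a bundle coming from the Grassmannian of planes.

The next theorem plays the role of the comparison of the Sen and Cousin maps in \cite{P} and \cite{BCGP}.

\begin{theorem}\label{cont}
Let $U$ be a standard polydisc about $o$, and $f\in\cF(U)$. If $f$ is the restriction of a classical form then $a(f)=0$. If $a(f)=0$ then $f$ is classical.
\end{theorem}
\begin{proof}
The first assertion follows from $R\Gamma(\PP,\cA)=0$. For the second, we may translate so that $U=\{|z_j|\leq|p|^{-1}\}$, and shrink $K_p$. We work over $L[s]/s^3$.

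Let $\mathrm{Fl}^\circ$ be the locus where the Pl\"ucker coordinate $x_{12}$ of $V_2$ has maximal absolute value. It is the product of a polydisc in the Grassmannian with the line of coordinates $[x_1:x_2]$. It is also a bundle in polydiscs over $D_1\cup D_2$. On $D_2$, let $\cI$ be the direct image from $\mathrm{Fl}^\circ$ of $\cL\cdot(x_{12}/x_2)^s$. It is the tensor product of $V^\tau$ with the bundle attached to a Banach representation of $M^\circ$, and $\cA\subset\cI/s$. As $x_{12}/x_2$ is a section of $(V_2/V_1)^{-1}$, the action of $GL_1$ on this representation does not depend on $s$.

Put $\cI^-=\cI(D_{12})/\cI(D_2)$. We apply the construction of $b$ to $\cI$ on $D_2$ and on $D_{12}$, and pass to cones. This gives
\[b':\sH(\cI^-)\ra \big(\mathcal{G}(D_{12})/\mathcal{G}(D_2)\big)\ho C.\]
Here $\mathcal{G}(D)$ is the space of sections on $X_K(D)$ of $\omega^\tau$ tensored with a trivial Banach bundle, and $G_L$ acts on it by $\chi^h$. By Lemma \ref{hasse} the quotient is a Banach space, free over $L[s]/s^3$.

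Next we define $\iota:\cA_s(U)\ra\cI^-$. Pull back to the part $|z_2|\leq|p|^{-1}$ of $\mathrm{Fl}^\circ$, expand in $z_2$, and apply the map, linear over the Grassmannian,
\[x_2^kx_1^{-1-k+s}\longmapsto\gamma_k\,x_1^{-1-k}x_2^{k-s}x_{12}^s,\qquad\gamma_k=\prod_{j=1}^k\frac{j}{j-s}.\]
Modulo $s^3$ we have $|\gamma_k|=O(k^2)$, so $\iota$ is continuous. It preserves the weights of the torus of $GL_2$. It commutes with $x_2\partial_{x_1}$ and $x_1\partial_{x_2}$, because $(k-s)\gamma_k=k\gamma_{k-1}$ and $x_2^{-1-s}$ is regular on $D_2$. Since $K_\varpi$ acts on $(x_1,x_2)$ by a cocycle close to $1$, the map $\iota$ is equivariant. Modulo $s$ it is the restriction map.

Lift $f$ to $\wt f\in\cF_s(U)/s^3$. As $a(f)=0$, we have $a(\wt f)=sy$ with $y\in\sH(\cA_s(U)/s^2)$. Let $y_0$ be the reduction of $y$ modulo $s$. By Proposition \ref{ba},
\[b(y_0)=P'(0)f.\]
On the other hand $G_L$ acts on the element $b'\iota a(\wt f)$ by $\chi^{h-s}$, while it acts on $\mathcal{G}$ by $\chi^h$. Applying (T) twice, we see that this element is divisible by $s^2$. Hence $b'\iota(y_0)=0$. Therefore the restriction of $b(y_0)$, and so that of $f$, vanishes in $\mathcal{G}(D_{12})/\mathcal{G}(D_2)$ modulo $s$.

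Thus $f|_{D_{12}}$ extends to $X_K(D_2)$ as a section of $\mathcal{G}/s$. The image of this extension in the Banach bundle $(\mathcal{G}/s)/\omega^\kappa$ vanishes over $D_{12}$, hence over $D_2$. So $f$ extends to a section of the vector bundle $e_*\omega^\kappa$ on $D_1\cup D_2$. For $j\geq3$, this set meets the polydisc $D_j$ in $\{\max(|x_1/x_j|,|x_2/x_j|)=1\}$. By Hartogs' lemma $f$ extends uniquely to each $D_j$, and hence to $\PP$.
\end{proof}

\section{Completed cohomology}
Let $\wt H^i$ be the completed cohomology \cite{E} of tame level $K^p$, and $\wt H=\wt H^d$. By \cite{S2} Theorem IV.2.1 we have $H^i(X_\infty,\hO)=\wt H^i\ho C$. So the first map in \eqref{gysin} gives a map
\[\ba:H^0(\pi^{-1}U,\pi^*\cV)\ra\wt H\ho\cA(U)\ho C\]
on all sections at infinite level, and for any equivariant bundle $\cV$. It commutes with $\TT$ and $G_L$. On a polydisc about $o$, in the standard trivialization of $\cV$, it is given coordinatewise by
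\[\ba(\Phi)=\pm\sum_\beta[\Phi z^{-\beta-1}]\,z^\beta dz,\]
where $[\;]$ is the \v{C}ech class for the corresponding translate of the covering $(D_i)$.

\subsection{Vanishing outside the middle degree}
The following is a variant of results of Boyer \cite{Bo}, Caraiani-Scholze \cite{CS} and Koshikawa \cite{Ko}. We need it without localizing at a residual representation. For a good place $\mathfrak l$ over $l$, let $\Delta_{\mathfrak l}\in\TT$ be the element $\prod_{i\neq j}(\beta_i-l\beta_j)$, where the $\beta_i$ are the roots of the Hecke polynomial of $GL_n(F_{\mathfrak l})$.

\begin{proposition}\label{van}
For every $K_p$ and every finite $p$-power torsion representation $\cB$ of $K_p$, the operator $\Delta_{\mathfrak l}$ kills $H^i(X_{K,\ov F},\cB)$ for $i\neq d$. If $\rho_y$ is irreducible, then $y(\Delta_{\mathfrak l})\neq0$ for some $\mathfrak l$.
\end{proposition}
\begin{proof}
By duality we may assume $i<d$. The variety has a smooth projective model at $\mathfrak l$, carrying an $l$-divisible group of dimension one and height $n$. Let $Z$ be the non-ordinary locus of the geometric special fiber. Its complement is affine, so $H^i(X_{K,\ov F},\cB)$ injects into $H^i(Z,\cB)$.

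A Hecke operator at $\mathfrak l$ defines a cycle on the scheme of quasi-isogenies, finite over the model. It acts on both groups by pull-back and trace. The trace is a map of sheaves, so the action on $H^i(Z,\cB)$ depends only on the multiplicities of the cycle in the geometric fibers over $Z$.

Take a point where the connected part has height $g\geq2$. Lift it to characteristic zero, and let $V^0\subset V$ be the connected part of the rational Tate module. Two lattices in $V$ specialize to the same quasi-isogeny if and only if they have the same image in $V/V^0$ and their intersections with $V^0$ have the same volume. So the multiplicities are obtained by taking the constant term along $GL_g\times GL_{n-g}$, and integrating over the fibers of $|\det|$ on $GL_g$. On Satake parameters this is the restriction to $(\beta,l\beta,\dots,l^{g-1}\beta,*,\dots,*)$, which kills $\Delta_{\mathfrak l}$.

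For the last claim, the Zariski closure of the image of $\rho_y\oplus\chi$ is reductive. So $\chi$ is non-trivial on the identity component of its center, which acts on $\rho_y$ by scalars. Hence the open condition that $\chi(g)$ is not a ratio of eigenvalues of $\rho_y(g)$ is non-empty. We conclude by Chebotarev's theorem.
\end{proof}

\begin{corollary}\label{crit}
Let $f\in M_\kappa^\dag$ be a $\TT$-eigenform with $\rho_f$ irreducible. Write $\cA_o=W_1\otimes V^\tau$. If the value $\ba(f)(o)$ is killed by some non-zero linear form on $W_1$, then $\ba(f)=0$ and $f$ is classical.
\end{corollary}
\begin{proof}
Since $\ba(f)$ is $K_p$-invariant, the distributions of finite order at $o$ which kill it form a $\mathfrak{gl}_n$-submodule of the generalized Verma module induced from $W_1^\vee$. Any non-zero vector of $W_1^\vee$ generates this module, so $\ba(f)=0$. By the Hochschild-Serre spectral sequence and Proposition \ref{van}, the kernel of $\sH(\cA(U))\ra\wt H\ho\cA(U)\ho C$ is killed by $\Delta_{\mathfrak l}^d$. Hence $a(f)=0$, and Theorem \ref{cont} applies.
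\end{proof}

\subsection{The Galois action}
We deduce semisimplicity from the congruence relation, following the method of Nekov\'a\v{r} \cite{N}. The closure of $\TT$ acting on $\wt H$ carries a pseudo-character $\Tr$, by the density established in the next proof. Fix $g_1,\dots,g_{n^2}\in G_F$ and put $\delta=\det(\Tr(g_ig_j))$. Let $c_i(g)$ be given by Cramer's rule, so that $\sum_ic_i(g)\Tr(g_ig_j)=\delta\,\Tr(gg_j)$.

\begin{proposition}\label{typ}
For all $g\in G_F$ we have $\delta\big(\delta g-\sum_ic_i(g)g_i\big)=0$ on $\wt H$. In particular, if $\rho_y$ is irreducible, the eigenspace $\wt H[y]$ is the tensor product of $\rho_y$ with a Banach space on which $G_F$ acts trivially.
\end{proposition}
\begin{proof}
The space $\wt H\ho C$ is a quotient of $\hO(\pi^{-1}D_{1\dots n})$. The class of a function $g/(x_1\cdots x_n)^r$ as in Lemma \ref{hasse} is a coefficient of the classical cohomology class $a(g)$, for the weight $(0,\dots,0,m)$ with $m=nr$. So it suffices to prove the identity on the spaces $R_y$ with Sen weights $(-m,1-n,\dots,-1)$ and $m$ large. If $y(\delta)=0$ there is nothing to prove. Otherwise $\rho_y$ is irreducible, and by (G1) it suffices to show that $R_y$ is semisimple.

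Let $\mathbf G\subset GL_{n,C}$ be the Zariski closure of the image of $\rho_y$. It is reductive and contains the Hodge-Tate cocharacter $\mu$. Take a maximal torus $\mathbf S$ containing $\mu$; it is diagonal in the eigenbasis of $\mu$. The weight on the first line is extreme in its $\mathbf G^\circ$-constituent. A root string of length $\geq3$ through it would give three Sen weights in arithmetic progression starting from $-m$, which is impossible. So this constituent is minuscule. As $\mathbf G$ permutes the constituents transitively, the normalizer of $\mathbf S$ is transitive on the $n$ lines. For $m$ large the conjugates of $\mu$ then span $\Q^n$, so $\mathbf S$ is the full diagonal torus. Thus each component of $\mathbf G$ contains a full coset of monomial matrices, and the elements with distinct eigenvalues are dense in $\mathbf G$.

Consider a self-extension of $\rho_y$ which is a subquotient of $R_y$, viewed as a deformation over the dual numbers. By (G2), the elements with distinct eigenvalues on $\rho_y$ act semisimply on it. So its trace is constant on a Zariski dense set, hence constant. By Carayol's lemma the extension splits. This proves the identity. For the last assertion choose the $g_i$ so that the $\rho_y(g_i)$ form a basis of the matrix algebra.
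\end{proof}

\section{Differential operators and classicality}
\subsection{The theta operators}
In this section $K_\varpi$ is the group of matrices in $GL_n(\Z_p)$ whose reduction modulo $p^c$ lies in $N_1$, with $c$ large, and $K_p^\varpi$ is small. Let $X_c(v)\subset X_K$ be the locus where $Hdg\leq v$ and the first basis vector generates the canonical subgroup of level $c$. For small $v$ it is finite \'etale over $Y(v)$, and $X_c(0)$ is the generic fiber of an Igusa variety. The preimages in $X_\infty$ of the $X_c(v)$ with $v>0$ are cofinal with the sets $\pi^{-1}(U)$ for $U\ni o$. Let $|\cdot|_v$ be the supremum norm on $X_c(v)$.

\begin{lemma}\label{convex}
For a function $\Phi$ on $X_c(v_0)$ and $v\leq v_0$ we have $|\Phi|_v\leq|\Phi|_0^{1-v/v_0}|\Phi|_{v_0}^{v/v_0}$.
\end{lemma}
\begin{proof}
On $Y(v_0)$, expand $\Phi=\sum b_j/\wt A^j$ as in \cite{K1} 2.6, where $\wt A$ lifts a large power $Ha^m$. Then $|\cdot|_v$ is equivalent to the norm $\sup_j|b_j|p^{jmv}$. This gives the inequality up to a constant, which disappears on taking powers of $\Phi$. On $X_c(v_0)$, apply this to the coefficients of the characteristic polynomial of $\Phi$ over $Y(v_0)$.
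\end{proof}

In particular restriction to $X_c(0)$ is injective. Also, a sequence which decays exponentially on $X_c(0)$ and grows at most exponentially on $X_c(v_0)$ decays exponentially on some $X_c(v)$ with $v>0$. The same holds for sections of vector bundles and of trivial Banach bundles.

Let $\mathcal P\ra X_K$ be the torsor of bases $(w_1,\dots,w_n)$ of the de Rham homology of $H$ such that $w_2,\dots,w_n$ span $\omega_{H^D}$. Its group is the lower triangular parabolic $\ov P$ with Levi $M$. By the Kodaira-Spencer isomorphism, each $Z\in\mathfrak{gl}_n$ defines a vector field on $\mathcal P$, characterized by $\nabla_Zw=wZ$. Together with the flat connection on $\omega^\tau$, this gives an action of $\mathfrak{gl}_n$ on $\cO_{\mathcal P}\otimes\omega^\tau$. Put $\theta_j=E_{1j}$ for $2\leq j\leq n$.

Write $\cV_o=W\otimes V^\tau$. A form $f$ of weight $\kappa$ is an $M$-equivariant map $\phi\mapsto f(\phi)$ from $W^\vee$ to the sections of $\cO_{\mathcal P}\otimes\omega^\tau$ which are killed by the $E_{j1}$, $j\geq2$. On $W^\vee$ the element $E_{11}$ acts by $k_n$, and $GL_{n-1}$ has highest weight $(-k_{n-1},\dots,-k_1)$.

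We recall from Serre-Tate theory (\cite{K2}, see also \cite{Ho2}) the following facts. On the Igusa tower, the unit root splitting lifts $\bw$ to a section $\bw^{ST}$ of $\mathcal P$, and $V^\tau$ is horizontal. The field $\theta_j$ is tangent to $\bw^{ST}$ and restricts, up to sign, to the integral derivation $\vartheta_j=q_j\partial/\partial q_j$. The element $1+p^{-1}E_{1j}\in B(\Q_p)$ acts by $q_j\mapsto\zeta_pq_j$. So, on Igusa functions, the average $\av_j$ over $1+p^{-1}\Z_pE_{1j}$ has norm $\leq1$, and it is the characteristic function of $p\Z_p$ evaluated at $\vartheta_j$.

Choose a section of $\mathcal P$ on some $X_c(v_0)$ which is congruent to $\bw^{ST}$ modulo $p^3$ on the ordinary locus. It induces a basis $\bw'$ of $\mathrm{Lie}H\oplus\omega_{H^D}$, which lies in $\bw M^\circ$ over a neighborhood of $o$. Its orbit under $\ov P^\circ=\{g\equiv1\bmod p^2\}$ over $X_c(v)$ is $X_c(v)\times\ov P^\circ$. Let $\cN_v$ be the Banach space of sections of $\omega^\tau$ on this orbit.

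The next lemma is a simple case of the $p$-adic iteration of the Gauss-Manin connection, due to Andreatta-Iovita \cite{AI} and Graham-Pilloni-Rodrigues Jacinto \cite{GPR}.

\begin{lemma}\label{calc}
For small $v>0$, the action of polynomials in the $\theta_j$ extends by continuity to maps $g(\theta):\cN_{v_0}\ra\cN_v$, for all functions $g$ analytic on $\{|\theta_j^p-\theta_j|<1,\ \forall j\}$. For $j\geq2$,
\begin{equation}\label{comm}
\begin{split}
[E_{11},g]&=\sum_k\theta_k\partial_kg,\\
[E_{j1},g]&=\sum_k(\partial_kg)(E_{jk}-\delta_{jk}E_{11})-\sum_k\theta_k\partial_k\partial_jg.
\end{split}
\end{equation}
Locally constant functions $g$ commute with $\mathfrak{gl}_n$.
\end{lemma}
\begin{proof}
Over the Igusa tower use the coordinates $\bw^{ST}(1+p^2Z)$, with $Z\in\mathrm{Lie}\,\ov P$. Then $\theta_j$ is integral, and modulo $p$ it is $\vartheta_j+\eta_j$. Here $\eta_j$ is the linear vector field given by the $\mathrm{Lie}\,\ov P$-component of $[Z,E_{1j}]$. This linear map has square zero, so $\eta_j^p\equiv0$. Also $\vartheta_j^p\equiv\vartheta_j$, and $\vartheta_j$ commutes with $\eta_j$. Hence $(\theta_j^p-\theta_j)^p\equiv0\pmod p$ on $\cN_0$.

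The $\theta_j$ are bounded on $\cN_{v_0}$. By Lemma \ref{convex}, the norm of $\prod_j(\theta_j^p-\theta_j)^{m_j}:\cN_{v_0}\ra\cN_v$ decays exponentially in $\sum m_j$ for small $v$. Every $g$ is a series in the monomials $\prod_j\theta_j^{i_j}(\theta_j^p-\theta_j)^{m_j}$ with $i_j<p$, whose coefficients have subexponential growth. So $g(\theta)$ is defined.

For polynomials, \eqref{comm} follows from $[E_{j1},\theta_k]=E_{jk}-\delta_{jk}E_{11}$ and $[[E_{j1},\theta_k],\theta_l]=-\delta_{jl}\theta_k-\delta_{jk}\theta_l$. Similarly $[E_{jk},g]=-\theta_k\partial_jg$ for $j,k\geq2$. These formulas pass to the limit.
\end{proof}

Let $\varepsilon$ be the characteristic function of the set where $|\theta_2|=1$ and $|\theta_j|<1$ for $j\geq3$. It preserves forms of weight $\kappa$. Restricting to the ordinary locus, we see that on such forms
\begin{equation}\label{eps}
\varepsilon=(1-\av_2)\,\av_3\cdots\av_n.
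\end{equation}

\subsection{Lifting eigenforms}
Index the rows and columns of $GL_{n-1}$ by $2,\dots,n$. Let $\ov P_1$ be its lower triangular parabolic with Levi $GL_1\times GL_{n-2}$. Let $W_0$ be the representation of this Levi with highest weight $(-k_{n-1};-k_{n-2},\dots,-k_1)$. Then $W^\vee$ is the space of algebraic functions $\phi:GL_{n-1}\ra W_0$ with $\phi(\gamma m)=\gamma\phi(m)$ for $\gamma\in\ov P_1$, under right translation.

Put $\xi_j=m_{2j}$ and $u_j=\xi_j/\xi_2$. Let $\cC$ be the space of functions with the same equivariance which are analytic on $\{|u_j|\leq1\}$, with $E_{11}$ acting by $k_n$. Thus
\[W^\vee\subset\cC=W_0\otimes L\langle u_3,\dots,u_n\rangle,\]
and $W^\vee$ contains all the polynomials of degree $\leq k_{n-2}-k_{n-1}$. The rescaled element $t_2$ acts on $\cC$ by $u_j\mapsto pu_j$. For $n=2$ we have $\cC=W^\vee$.

The next proof is the lifting argument of Greenberg \cite{Gr} for modular symbols.

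\begin{lemma}\label{lift}
Let $f$ be as in Theorem \ref{main} (2), and fixed by $N_1(\Z_p)$. For $c$ large and $v$ small, $f$ extends to a continuous $\mathrm{Lie}\,M$-linear map $T:\cC\ra\cN_v$. Its values are killed by the $E_{j1}$ and have the same $\TT$-eigenvalues as $f$.
\end{lemma}
\begin{proof}
We may assume $n\geq3$. Take $c$ so large that $f$ and $\bw'$ are defined over $U=\{|z_j|\leq|p|^{c-1}\}$, and that $f$ is fixed by $K'=K_pN_2(\Z_p)$. This group acts on $\bw$ by a cocycle with values in $M^\circ\cdot(N_2\cap M)(\Z_p)$, which acts isometrically on $\cC$.

Let $\mathcal S$ be the Banach space of $K'$-invariant continuous maps $\cC\ra\hO(\pi^{-1}U)\otimes V^\tau$ on which $G_L$ acts by $\chi^h$. In the basis $\bw'$, these are the continuous maps $\cC\ra H^0(X_K(U),\omega^\tau)$ invariant under the finite group $K'/K_p$. So $f$ extends to some $T_0\in\mathcal S$, by averaging. The formula for $U_2$ defines a bounded operator on $\mathcal S$, and it can be written as
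\[U_2=\sum_{\gamma\in (N_2\cap M)(\Z/p)}\gamma^*\,t_2^*\,\av_3\cdots\av_n.\]
Let $|\cdot|_0$ be the supremum norm on $\pi^{-1}(o)$. The $\av_j$ have norm $\leq1$ for it. Hence, if $T'\in\mathcal S$ vanishes on $W^\vee$, then so does $U_2T'$, and
\[|U_2T'|_0\leq|p|^{k_{n-2}-k_{n-1}+1}|T'|_0.\]
Put $T_m=u^{-m}U_2^mT_0$. Since $T_1-T_0$ vanishes on $W^\vee$, the slope hypothesis shows that $T_{m+1}-T_m$ decays exponentially on the ordinary locus. By Lemma \ref{convex}, $T_m$ converges on some $X_c(v)$ to an extension $T$ of $f$.

If $\mathsf t\in\TT$ kills $f$, then $\mathsf tT_0$ vanishes on $W^\vee$. So $\mathsf tT=\lim u^{-m}U_2^m\mathsf tT_0$ vanishes on the ordinary locus, hence vanishes. Finally, the rule $T(\phi)(\bw'm)=T(m\phi)(\bw')$ for $m\in M^\circ$ turns $T$ into a map to $\cN_v$.
\end{proof}

\subsection{The logarithm of theta}
\begin{proposition}\label{log}
Let $f$ be as in Theorem \ref{main} (2), and fixed by $N_1(\Z_p)$. Then $\ba(\varepsilon f)=0$.
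\end{proposition}
\begin{proof}
Put $\zeta=\sum_{j\geq2}\theta_ju_j$, where $u_2=1$. Then $g=\varepsilon\log\zeta$ is a function as in Lemma \ref{calc}, with values in $L\langle u_3,\dots,u_n\rangle$. Extend $T$ by the rule $T(g'(\theta)\phi)=g'(\theta)T(\phi)$ and by continuity. For $\phi\in W^\vee$ put
\[\Phi=T(g\phi)\in\cN_v,\]
after shrinking $v$. It has the same $\TT$-eigenvalues as $f$, since $\TT$ commutes with $\mathfrak{gl}_n$.

We claim that $E_{j1}\Phi=0$ for $j\geq2$. First, for any $\psi\in\cC$,
\begin{equation}\label{euler}
\sum_{k\geq2}E_{jk}(u_k\psi)=(d-1-k_{n-1})u_j\psi.
\end{equation}
Indeed, put $\psi'=\psi/\xi_2$. As $E_{jk}\xi_k=\xi_j$, the left side is $d\,\xi_j\psi'+\sum_k\xi_kE_{jk}\psi'$. At the point $m$, the operator $\sum_k\xi_kE_{jk}$ is the derivative on the left by the matrix $\sum_im_{ij}E_{i2}$. This matrix lies in $\mathrm{Lie}\,\ov P_1$, with Levi component $\xi_jE_{22}$. So it multiplies $\psi'$ by $(-k_{n-1}-1)\xi_j$, which gives \eqref{euler}.

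Now $\partial_kg=\varepsilon u_k/\zeta$ and $\sum_k\theta_k\partial_k\partial_jg=-\varepsilon u_j/\zeta$. Put $\psi=\varepsilon\phi/\zeta$, and let the $E_{jk}$ act on the factor $\cC$ only. By \eqref{comm} and \eqref{euler},
\[E_{j1}\Phi=T\Big(\sum_kE_{jk}(u_k\psi)-k_nu_j\psi+u_j\psi\Big)=(d-k_{n-1}-k_n)\,T(u_j\psi).\]
This vanishes by \eqref{wall}.

So $\Phi$ descends to $\bw'M^\circ$, and we can evaluate it at $\bw$ over a neighborhood of $o$. By \eqref{comm} we have $E_{11}\Phi=k_n\Phi+(\varepsilon f)(\phi)$. Since $\Phi$ is defined over $L$, formula \eqref{frame} gives
\[\sigma\big(\Phi(\bw)\big)=\chi(\sigma)^h\Big(\Phi(\bw)-\log\chi(\sigma)\,(\varepsilon f)(\phi)(\bw)\Big).\]
Apply $\ba$. The resulting classes have coefficients in $\wt H[y]\ho C$, where $y$ is the eigensystem of $f$. By Proposition \ref{typ} and the Hodge-Tate hypothesis, this space is a finite sum of spaces $E\ho C(i)$ with trivial action on $E$. By (T) we get $\ba((\varepsilon f)(\phi)(\bw))=0$. As $\phi$ varies, these are the coordinates of $\ba(\varepsilon f)$.
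\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Let $S$ be a smooth representation of $B(\Q_p)$. Its coinvariants under $N_2(\Q_p)$ are the localization of $S^{N_2(\Z_p)}$ at $U_2$. So the eigenspace $S_u=\ker(U_2-u)$ is identified with an eigenspace of $t_2$ in the coinvariants. In this way $(B/N_2)(\Q_p)$ acts on $S_u$, functorially in $S$.

Take for $S$ the $\TT$-eigenspace of $f$ in $M_\kappa^\dag$, and let $\ov S$ be its quotient by the kernel of $\ba$. Write $N(J)=1+JE_{12}$ for a subgroup $J\subset\Q_p$. The $\av_j$ with $j\geq3$ act trivially on the coinvariants. So Proposition \ref{log} and \eqref{eps} show that an element of $S_u$ fixed by $N(\Z_p)$ has the same image in $\ov S_u$ as its average over $N(p^{-1}\Z_p)$. Conjugating by the torus, the same holds for $N(p^m\Z_p)\subset N(p^{m-1}\Z_p)$ and all $m\in\Z$. Hence $N(\Q_p)$ acts trivially on the image of $S_u$ in $\ov S_u$.

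Let $f'\in S_u$ be the translate of $f$ by $t_1^m$, that is, the average of $(t_1^m)^*f$ over $N_2(\Z_p)$. For $m$ large it is defined over $\{|z_2|\leq|p|^{-1},\ |z_j|\leq|p|\ (j\geq3)\}$. Let $\ell$ be the line $x_3=\dots=x_n=0$, with coordinate $t=x_1/x_2$. Restrict $\ba(f')$ to $\ell$, and project it to the quotient $\cL|_\ell$ of $\cA|_\ell$, which is a sum of copies of $\cO(-1)$. We get a section $\Psi$ on $\{|t|\geq|p|\}$, with coefficients in $\wt H\ho C$.

Its translate by $1+E_{12}$ is defined on $\{|t+1|\geq|p|\}$. By the above it has the same germ at $o$ as $\Psi$. These two discs cover $\ell$ and have connected intersection. So $\Psi$ extends to $\ell$, and $\Psi=0$ because $H^0(\ell,\cO(-1))=0$.

By Corollary \ref{crit} we have $\ba(f')=0$. As $t_1$ is invertible on $\ov S_u$, also $\ba(f)=0$. So $f$ is classical by the same corollary.
\end{proof}

\section{Families and classicality on the eigenvariety}
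Let $f\in H^0(X(v),\omega^\kappa)$ be an eigenform of finite slope, with eigensystem $x$ and $\rho_x$ irreducible. Choose a large power $r$ of $|p|$, and put
\[U=\{|z_2|\leq r,\ |z_j|\leq|p|r\ (j\geq3)\},\qquad U'=\{z\in U:\ |z_2|=r\}.\]
Let $K_\varpi$ be the group of matrices in $GL_n(\Z_p)$ which are upper triangular modulo $p^c$, with $c$ large. It preserves $U$ and $U'$, and $f\in\cF(U)$.

We use $(h_1,\dots,h_n)$ as coordinates on $\W$ near $\kappa$, and let $\Lambda$ be the completed local ring there. Let $\mathcal J$ be the analytic induction to $K_\varpi$ of the character $\mathrm{diag}(a_j)\mapsto\prod a_j^{j-n-h_j}$ of $B(\Z_p)$, tensored with $V^\tau$. We use the slope decompositions, base change and control theorem for the overconvergent cohomology $H^*(X_{K,\ov F},\mathcal J)$, see \cite{Ha}.

By Proposition \ref{van}, its completion at $x$ is a finite free $\Lambda$-module $\mathbf H$ in degree $d$, whose formation commutes with base change. By the primitive comparison theorem \cite{S1}, the corresponding part of $\sH(\mathcal J)$ is $\mathbf H\ho C$. Let $R\subset\mathrm{End}_\Lambda(\mathbf H)$ be the Hecke algebra, and $\mathfrak m$ its maximal ideal. It is the completed local ring of an eigenvariety in which very regular classical points accumulate, and which is reduced by \cite{Ch} Proposition 3.9. By Hochschild-Serre, the identity of Proposition \ref{typ} holds on $\mathbf H$. Hence
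\[\mathbf H=\rho_R\otimes_R\mathbf M,\]
where $\rho_R$ deforms $\rho_x$ and $\mathbf M$ is free over $\Lambda$. By interpolation, the Sen polynomial of $\rho_R$ has the roots $h_1,\dots,h_n\in\Lambda$.

For $i=1,2$, let $\W_i$ be the curve through $\kappa$ on which $h_i=h-s$ and the other coordinates are constant. Restrict sections of $\cA$ to the line $\ell$, and project to the $B$-equivariant quotient $\cO(-1)\otimes V^\tau$ of $\cL|_\ell$. A section of $\cA\cdot x_1^s$ on $U$ gives $\phi(z_2)x_1^{-1+s}$, and we take $\phi(0)$. A section of $\cA\cdot x_2^s$ on $U'$ gives $\phi(z_2)x_1^{-1}x_2^s$, and we take the constant term of the Laurent series $\phi$. The latter is a residue in the coordinate $x_1/x_2$, so it is invariant under translations.

These two functionals are eigenvectors for $B(\Z_p)$, with the characters of $\W_1$ and $\W_2$, and they agree for $s=0$. By Frobenius reciprocity they give maps to $\mathcal J$. Composing with $a$ and projecting to the part at $x$, we get
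\[a_1:\cF_s(U)\ra\mathbf H|_{\W_1}\ho C,\qquad a_2:\cF_s(U')\ra\mathbf H|_{\W_2}\ho C,\]
where $\cF_s(U')$ is formed with $x_2^s$. The map $a_1$ commutes with $\TT$ and the $U_i$. The group $G_L$ acts by $\chi^{h-s}$ on the images of both maps. Modulo $s$ we have
\begin{equation}\label{a12}
a_1(f')=a_2(f'|_{U'})\qquad\text{for all } f'\in\cF(U).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} (1)]
By \cite{Sh} Proposition 5.2, the point $x$ comes from an eigenform $f\in H^0(X(v),\omega^\kappa)$. If $\rho_x$ is Hodge-Tate, then $f$ is classical of some level by part (2). It is fixed by the elements of the Iwahori subgroup which stabilize $o$. A large power of $U_1$ takes such a classical form to one of Iwahori level, and $U_1f$ is a non-zero multiple of $f$. So $f\in H^0(X,\omega^\kappa)$.

Conversely, let $f\neq0$ be a classical eigenform for $x$. As $U_1$ is compact on $\cF_s(U)$, we can lift $f$ to a generalized eigenvector $\wt f\in\cF_s(U)/s^2$. Let $E$ be the generalized eigenspace of $x$ in $H^d(X_{K,\ov F},\cA(U))$. Since $a(f)=0$, we have $a(\wt f)=sy$, with a unique $y\in E\otimes C$ by Proposition \ref{van}. Then $G_L$ acts on $y$ by $\chi^h$, and $b(y)=P'(0)f\neq0$.

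The map $\cA(U)\ra\mathcal J$ is injective, so $E$ embeds in $\mathbf H\otimes_\Lambda L$. Thus $E=\rho_{R_0}\otimes_{R_0}\mathbf M_0$, where $R_0=R\otimes_\Lambda L$. Let $N$ be the Sen operator minus $h$. On the summand of $\rho_{R_0}\otimes C$ of weight $h$, which is free of rank two, we have $N^2=0$. Suppose that $\rho_x$ is not Hodge-Tate. Then $N\neq0$ modulo $\mathfrak m$ on this summand, so it is conjugate to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. As $Ny=0$, it follows that $y\in N(E\otimes C)$. But $b$ kills the image of $N$, since its target is Hodge-Tate of weight $h$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (3)]
By Corollary \ref{crit} it suffices to show that $a_1(f)=0$ at $s=0$. Let
\[D=\varprojlim_m\big(\rho_R/\mathfrak m^m\otimes B_{dR}[\log t]\big)^{G_L}\]
be Fontaine's module \cite{Fo}. It is free of rank $n$ over $R$, filtered by direct summands. It has an operator $\nu$, which induces the Sen operator minus an integer on each graded piece. As $\rho_x$ is de Rham, $\nu\equiv0\pmod{\mathfrak m}$. The smallest step $D^\circ$ of the filtration has rank two, and corresponds to the weights $h_1,h_2$. So we may view $a_1$ and $a_2$ as taking values in $D^\circ\otimes_R\mathbf M|_{\W_i}$, with $\nu a_i=-sa_i$.

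We use the analytic continuation of crystalline periods of Kisin \cite{Ki}, in the form given by \cite{KPX}. Consider the $(\varphi,\Gamma)$-module of $\rho^\vee\chi^{h_1}$ near $x$, with $\varphi$ divided by $\alpha$. Its cohomology is a perfect complex, compatible with base change. By (G3) and semicontinuity, its $H^0$ has dimension $\geq1$ at every point. By hypothesis it has dimension $1$ at $x$. The base being reduced, $H^0$ is free of rank one near $x$ and commutes with base change. A generator gives a surjection
\[\lambda:D\ra R,\qquad\lambda\nu=(h_1-h)\lambda.\]

On $\W_2$ we have $\lambda\nu=0$. So $s\lambda a_2=0$, and $\lambda a_2=0$. By \eqref{a12} we can write $\lambda a_1=s\beta$, with a Hecke equivariant map $\beta:\cF_s(U)\ra\mathbf M|_{\W_1}$.

Let $R_1$ be the quotient of $R$ which acts faithfully on the image of $H^d(X_{K,\ov F},\cA_s(U))$ in $\mathbf H|_{\W_1}$. It has no $s$-torsion, and $R$ acts through it on the images of $a_1$ and $\beta$. For large integers $s$, the part of bounded slope of this cohomology is classical, because $H^0(\PP,\cA_s)$ contains all the polynomials of degree $<s$. So it is de Rham by (G1). By interpolation of the modules $D_{dif}^+/t^m$ (see \cite{BeC}), we get $\nu(\nu+s)=0$ on $D\otimes R_1$.

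On $D\otimes R_1$ the operator $\nu$ has the eigenvalue $-s$ once and $0$ otherwise, and $\lambda\nu=-s\lambda$. So $\nu$ is nilpotent on $\ker\lambda$, and therefore zero there. This means that $\nu(z)=\lambda(z)z_0$ for some $z_0\in D\otimes R_1$. As $\nu\equiv0\pmod{\mathfrak m}$, we have $z_0\in\mathfrak m(D\otimes R_1)$. Now $-sa_1=\nu a_1=z_0\otimes s\beta$, so that
\[a_1=-z_0\otimes\beta.\]
At $s=0$ the element $\beta(f)$ is killed by $\mathfrak m$, since $f$ is an eigenform. Hence $a_1(f)=0$.
\end{proof}

\begin{remark}\label{open}
We expect that every $\TT$-eigenform $f\in M_\kappa^\dag$ on the wall \eqref{wall}, with $\rho_f$ irreducible and de Rham at $\varpi$, is classical. Theorem \ref{main} proves this for $n=2$. For $n\geq3$, among the eigenforms of finite slope in $H^0(X(v),\omega^\kappa)$, it leaves out only those which have both $U_2$-slope $\geq k_{n-2}-k_{n-1}+1$ and a multiple period for $\alpha$. Among the forms of infinite slope it treats only those of small $U_2$-slope. We have not considered the points of $\cE$ which do not come from sections of the algebraic bundle $\omega^\kappa$, nor the walls of the non-holomorphic limits of discrete series.
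\end{remark}

\end{document}
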